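\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\makeatletter
\newtheorem*{rep@theorem}{\rep@title}
\newenvironment{reptheorem}[1]{\def\rep@title{Theorem \ref{#1}}\begin{rep@theorem}}{\end{rep@theorem}}
\makeatother

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sbs}{\subseteq}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\LF}[1]{\mathrm{LF}(#1)}
\newcommand{\Dbar}{\overline{D}}

\begin{document}

\title[Absolute Lipschitz Retracts over RNP Spaces]{Absolute Lipschitz Retracts over Radon-Nikod\'ym and Schur Spaces}
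\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every separable Banach space $X$ embeds linearly and isometrically into a separable Banach space $Z$ such that $Z$ is an absolute Lipschitz retract, with a universal constant, and $Z/X$ has the Radon-Nikod\'ym and Schur properties. In particular, every separable Radon-Nikod\'ym space can be enlarged to a target for which both McShane's extension theorem and Rademacher's differentiation theorem hold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Call a Banach space $X$ an \emph{RNP space}, or say that it has the \emph{Radon-Nikod\'ym property}, if all Lipschitz curves in $X$ have a derivative almost everywhere. These are the targets for which Rademacher's theorem holds, and they are the setting of the differentiation and nonembedding theory of Cheeger-Kleiner \cite{CK}. The problem of deciding which metric spaces biLipschitz embed into an RNP space led Gartland \cite{G} to study the RNP in Lipschitz free spaces, together with the \emph{Schur property}, which asks that weakly convergent sequences converge in norm. Aliaga, Gartland, Petitjean, and Proch\'azka \cite{AGPP} then showed that the free space over a complete metric space $M$ has either property exactly when $M$ is purely 1-unrectifiable.

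Real-valued Lipschitz analysis rests on a second theorem besides Rademacher's, namely McShane's extension theorem. It is the tool that assembles maps defined on pieces of a space into a map on the whole space. This suggests the following question.

\begin{question} \label{q:ext}
Let $X$ be a separable RNP space, $M$ a metric space, and $A \sbs M$. Does every Lipschitz map $A \to X$ extend to a Lipschitz map from $M$ into some RNP space containing $X$?
\end{question}

A metric space $Z$ is an \emph{absolute $\lambda$-Lipschitz retract} if every metric space containing $Z$ admits a $\lambda$-Lipschitz retraction onto $Z$. Equivalently, every $L$-Lipschitz map into $Z$ from a subset of a metric space has a $\lambda L$-Lipschitz extension to the whole space. Asking for one enlargement of $X$ that serves all $M$ and $A$ gives a stronger question.

\begin{question} \label{q:ALR}
Is every separable RNP space a subspace of an RNP space that is an absolute Lipschitz retract?
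\end{question}

There are good reasons to expect negative answers. Take $A = X = \ell^1$, embedded linearly in $M = C[0,1]$, and let $T: C[0,1] \to Y \supseteq X$ be a bounded linear extension of the identity. Then $T$ is not weakly compact, so $Y$ contains $c_0$ by a theorem of Pe\l czy\'nski \cite{Pe}. Thus the linear version of Question \ref{q:ext} is false. If $Y$ is a dual space, a Lipschitz extension can be converted to a linear one (\cite{L}, \cite[Theorem 7.2]{BL}), so no reflexive space or separable dual can be used in this example. Moreover, the classical infinite-dimensional absolute Lipschitz retracts, which are $\ell^\infty(\Gamma)$, $c_0$, and $C(K)$ for $K$ compact metric (\cite{L}, \cite{K07}), all contain $c_0$.

The closest positive result is linear and finite-dimensional. Recall that an \emph{$\mathcal{L}_\infty$-space} is a Banach space in which every finite-dimensional subspace lies in a copy of some $\ell^\infty_n$, with uniformly bounded distortion.

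\begin{theorem}[Bourgain-Pisier \cite{BP}] \label{thm:BP}
Every separable Banach space $X$ embeds linearly and isometrically into a separable $\mathcal{L}_\infty$-space $Z$ such that $Z/X$ has the RNP and the Schur property.
\end{theorem}

A Banach space that is an absolute Lipschitz retract is an $\mathcal{L}_\infty$-space (see \cite[Chapter 7]{BL}), but the converse fails even for separable spaces \cite{S}. Our main result strengthens Theorem \ref{thm:BP} to the full nonlinear extension property.

\begin{reptheorem}{thm:main}
Every separable Banach space $X$ embeds linearly and isometrically into a separable Banach space $Z$ such that
\begin{enumerate}
\item $Z$ is an absolute $1500$-Lipschitz retract,
\item $Z/X$ has the RNP and the Schur property,
\item every bounded operator $X \to C[0,1]$ extends to $Z$ with the same norm.
\end{enumerate}
\end{reptheorem}

We have not optimized the constant. The main new tool is a hierarchy of spaces of Lipschitz functions, each finite-dimensional on neighborhoods of finite sets, in which the size of the neighborhoods shrinks from one level to the next (Definition \ref{def:H}). We obtain several corollaries, using standard facts collected in Section \ref{sec:prelims}. The first answers Questions \ref{q:ext} and \ref{q:ALR}.

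\begin{corollary} \label{cor:RNP}
Let $P$ be the RNP, the Schur property, or both. Every separable Banach space with $P$ is a subspace of a separable Banach space with $P$ that is an absolute $1500$-Lipschitz retract.
\end{corollary}

\begin{proof}
Both properties pass from $X$ and $Z/X$ to $Z$.
\end{proof}

The free space $\LF{M}$ fails both properties as soon as $M$ contains a nonconstant Lipschitz curve. The next corollary shows that the embedding theorem of \cite{AGPP} nevertheless holds inside an arbitrary ambient space.

\begin{corollary}
Let $A$ be a separable, complete, purely 1-unrectifiable subset of a metric space $M$. Then there is a $1500$-Lipschitz map from $M$ into a Banach space with the RNP and the Schur property that is isometric on $A$.
\end{corollary}

\begin{proof}
Apply Corollary \ref{cor:RNP} to $\LF{A}$, and extend the canonical isometric embedding of $A$.
\end{proof}

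By Aharoni's theorem \cite{A}, any two separable Banach spaces that contain $c_0$ biLipschitz embed into each other. Absolute Lipschitz retracts in general behave very differently.

\begin{corollary}
There are continuum many separable Banach spaces that are absolute Lipschitz retracts, none of which biLipschitz embeds into another.
\end{corollary}

\begin{proof}
For $p \in (1,\infty)$, let $Z_p$ be given by Theorem \ref{thm:main} for $X = \ell^p$. Suppose $Z_p$ biLipschitz embeds into $Z_q$. Since $Z_q$ has the RNP, it contains a sequence equivalent to the unit vector basis of $\ell^p$. This sequence is weakly null, so its image in the Schur space $Z_q/\ell^q$ is norm null. Hence a subsequence is equivalent to a seminormalized block sequence in $\ell^q$, which forces $p = q$.
\end{proof}

No RNP space contains a biLipschitz copy of $C[0,1]$. The last corollary shows that our retracts can come within an arbitrarily small loss of modulus of having $C[0,1]$ as a factor.

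\begin{corollary} \label{cor:uniform}
Let $\omega: [0,\infty) \to [0,\infty)$ be continuous, increasing, and concave, with $\omega(0) = 0$, $\omega(s) \geq s$, and $\omega(s)/s \to \infty$ as $s \to 0$. There are a separable absolute Lipschitz retract $Z$ with the RNP and the Schur property, a Banach space $Y$, and a bijection $Z \to C[0,1] \oplus_\infty Y$ that has modulus of continuity at most $2\omega$ in both directions.
\end{corollary}

\begin{proof}
We follow Kalton's lifting argument from \cite{K04}. Let $X$ be the free space over $C[0,1]$ with the metric $\omega(\|x-y\|)$. It has the Schur property by \cite[Theorem 4.6]{K04}, and hence also the RNP. Let $Z$ be given by Theorem \ref{thm:main}. The identity of $C[0,1]$ linearizes to a contraction $X \to C[0,1]$, which extends to a contraction $Q: Z \to C[0,1]$ with $Q\delta_x = x$. Put $Y := \ker Q$. The map $z \mapsto (Qz, z - \delta_{Qz})$ has inverse $(x,y) \mapsto \delta_x + y$, and both have the stated modulus.
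\end{proof}

\subsection{Related Work}
The first infinite-dimensional $\mathcal{L}_\infty$-spaces with the RNP and the Schur property are due to Bourgain-Delbaen \cite{BD}. Our recursive definition of $Z$ is in the spirit of theirs, and Theorem \ref{thm:criterion} is a dual form of the argument that Bourgain-Pisier \cite{BP} use for their inductive limits. Cutting off Lipschitz functions near finite sets and gluing disjointly supported pieces is how the Schur property is obtained in \cite{K04} and \cite{G}. The device of suppressing a point of a dense sequence when an earlier point is nearby goes back to Aharoni \cite{A}. The geometric weights on the levels of our hierarchy were suggested by the interpolation method of \cite{DFJP}.

Two recent preprints concern neighboring problems. Su\'arez \cite{S} embeds every separable Banach space into a separable $\mathcal{L}_\infty$-space whose ball is not a uniform retract of its bidual ball, and which is therefore not an absolute Lipschitz retract. The preprint \cite{O} constructs a Banach space with no linear copy of $c_0$ that contains a biLipschitz copy of every separable metric space. Such a space necessarily fails the RNP. Neither result is used in our proofs.

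\section{Preliminaries, Notation, Conventions} \label{sec:prelims}
Banach spaces are real, $\boldsymbol{B_V}$ is the closed unit ball of $V$, and $\boldsymbol{s_+} := \max\{s,0\}$. Dual balls carry the weak* topology. The proof of Theorem \ref{thm:main} uses only elementary functional analysis and the scalar martingale convergence theorem. The corollaries use three further facts.
\begin{itemize}
\item If $X \sbs Z$ is a closed subspace and both $X$ and $Z/X$ have the RNP, then so does $Z$. The same holds for the Schur property (see \cite{CG}).
\item A separable Banach space that biLipschitz embeds into an RNP space is isomorphic to a subspace of it (\cite{HM}; see also \cite[Chapter 7]{BL}).
\item The Lipschitz free space $\boldsymbol{\LF{M}}$ over a pointed metric space $M$ is spanned by an isometric copy $\{\delta_p\}_{p \in M}$ of $M$, and basepoint-preserving Lipschitz maps from $M$ into Banach spaces extend linearly to $\LF{M}$ with the same norm. For complete $M$, the RNP of $\LF{M}$, the Schur property of $\LF{M}$, and pure 1-unrectifiability of $M$ are equivalent (\cite[Theorem C]{AGPP}).
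\end{itemize}
The two descriptions of absolute Lipschitz retracts given above are equivalent for the usual reason: embed $Z$ isometrically into some $\ell^\infty(\Gamma)$, extend coordinatewise by McShane's theorem, and retract.

\section{A Criterion for the Radon-Nikod\'ym and Schur Properties}
This section proves the criterion that will be applied to $Z/X$.

\begin{definition}
Let $Y$ be a closed subspace of a Banach space $V$, and let $\eta > 0$. A nonempty bounded set $S \sbs Y^*$ is $\boldsymbol{\eta}$\textbf{-flexible} (relative to $V$) if for every $\varphi \in S$ there is a finite-dimensional subspace $E_\varphi \sbs V$ with the following property: whenever $\theta \in B_{V^*}$ vanishes on $E_\varphi$, the functional $\varphi + \eta\theta|_Y$ belongs to the weak* closure of $S$.
\end{definition}

\begin{theorem} \label{thm:criterion}
If $Y^*$ contains an $\eta$-flexible set, then $Y$ has the Schur property and the RNP.
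\end{theorem}

\begin{proof}
Let $S$ be $\eta$-flexible. Suppose first that $(y_n)$ is a weakly null sequence of unit vectors in $Y$. For every finite-dimensional $E \sbs V$, we have $\liminf_n \dist(y_n,E) \geq 1/2$. Indeed, suppose $\|y_n - e_n\| \leq r$ along a subsequence, with $e_n \in E$. We may assume $e_n \to e$. Weak lower semicontinuity of the norm gives $\|e\| \leq r$, and so $1 \leq 2r$.

We construct $\varphi_k \in S$ and $n_1 < n_2 < \dots$ such that $\varphi_k(y_{n_i}) > \eta/4$ for $i \leq k$. Let $\varphi_0 \in S$ be arbitrary. Given $\varphi_k$, let $E$ be the span of $E_{\varphi_k}$ and $y_{n_1},\dots,y_{n_k}$. Choose $n_{k+1}$ so large that $\dist(y_{n_{k+1}},E) > 1/3$ and $|\varphi_k(y_{n_{k+1}})| < \eta/12$. By Hahn-Banach, there is $\theta \in B_{V^*}$ vanishing on $E$ with $\theta(y_{n_{k+1}}) > 1/3$. Then $\varphi_k + \eta\theta$ exceeds $\eta/4$ at $y_{n_1},\dots,y_{n_{k+1}}$, and by flexibility so does some $\varphi_{k+1} \in S$. A weak* cluster point of $(\varphi_k)$ is at least $\eta/4$ at every $y_{n_i}$, a contradiction. Thus $Y$ has the Schur property.

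Now let $\gamma: [0,1] \to Y$ be Lipschitz. Let $\mathcal{F}_n$ be the $n$th dyadic algebra on $[0,1)$, and let $f_n$ equal the difference quotient of $\gamma$ on each atom of $\mathcal{F}_n$. Then $(f_n)$ is a uniformly bounded martingale. It suffices to show that it converges in $L^1([0,1);Y)$, for then $\gamma - \gamma(0)$ is the indefinite Bochner integral of the limit and is differentiable almost everywhere. Set
$$\alpha := \sup\{\E[\Phi(f_n)] : n \geq 0, \ \Phi: [0,1) \to S \text{ is constant on the atoms of } \mathcal{F}_n\}.$$
This is finite. Given $\eps > 0$, choose $n$ and $\Phi$ with $\E[\Phi(f_n)] > \alpha - \eta\eps$, and let $E$ be the sum of the spaces $E_\varphi$ over the finitely many values $\varphi$ of $\Phi$. For $m \geq n$, choose $\Theta: [0,1) \to B_{V^*}$, constant on the atoms of $\mathcal{F}_m$, whose values vanish on $E$ and satisfy $\Theta(f_m) = \dist(f_m,E)$. Applying flexibility on each atom and then the martingale property, we get
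$$\alpha \geq \E[(\Phi + \eta\Theta)(f_m)] = \E[\Phi(f_n)] + \eta\,\E[\dist(f_m,E)].$$
Hence $\E[\dist(f_m,E)] \leq \eps$ for all $m \geq n$. Choose $\theta_1,\dots,\theta_r \in B_{V^*}$ such that $\|e\| \leq 2\max_i |\theta_i(e)|$ for $e \in E$. Then
$$\|v\| \leq 2\max_i|\theta_i(v)| + 3\,\dist(v,E) \qquad (v \in V).$$
The bounded scalar martingales $(\theta_i(f_m))_m$ converge in $L^1$, so
$$\limsup_{m,m' \to \infty} \E\|f_m - f_{m'}\| \leq 6\eps.$$
Since $\eps$ was arbitrary, $(f_m)$ is Cauchy.
\end{proof}

\section{The Absolute Lipschitz Retract}
Throughout this section, \textbf{fix a separable Banach space} $\boldsymbol{X}$ and the constants
$$\boldsymbol{\Lambda := 700}, \qquad \boldsymbol{\eta := 1/18}.$$
We first derive the main theorem from three later results, and then prove those results.

\subsection{Proof of Theorem \ref{thm:main}}

\begin{theorem} \label{thm:main}
Every separable Banach space $X$ embeds linearly and isometrically into a separable Banach space $Z$ such that
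\begin{enumerate}
\item $Z$ is an absolute $1500$-Lipschitz retract,
\item $Z/X$ has the RNP and the Schur property,
\item every bounded operator $X \to C[0,1]$ extends to $Z$ with the same norm.
\end{enumerate}
\end{theorem}

\begin{proof}
In Section \ref{ss:Z} we construct a compact metrizable space $K$ and closed subspaces $X \sbs Z \sbs C(K)$. Item (1) is Theorem \ref{thm:retract}. By Theorem \ref{thm:flexible}, $(Z/X)^*$ contains a set that is $\eta$-flexible relative to $C(K)/X$, so Theorem \ref{thm:criterion} gives (2). Item (3) is Lemma \ref{lem:operators}.
\end{proof}

\subsection{Proof Sketch and Outline of Lemma Structure}
This subsection is motivation only. Suppose $Z \sbs C(K)$ has a dense sequence $(z_i)$, and $w$ is a point of a larger metric space. McShane's formula suggests sending $w$ to the function $\inf_i (z_i + d(w,z_i))$ on $K$. We modify the formula so that it involves only finitely many $z_i$ near each point outside $Z$ (Lemma \ref{lem:McShane}). We can then choose the $z_i$ recursively so that $Z$ contains every value of the formula.

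Closing a space under such lattice operations tends to produce copies of $c_0$. To prevent this, we add to the formula a Lipschitz error term, and we make the error term a coordinate of $K$. Changing this coordinate can cancel the nonlinearity of the formula. In this way a linear perturbation of a point evaluation on $Z$ becomes another point evaluation, which is the source of flexibility.

The difficulty is to perturb repeatedly without increasing the Lipschitz constant of the error. We arrange that each new error is disjointly supported from the old one. This requires that errors can be cut off outside a neighborhood of a finite set, and that they span a finite-dimensional space on that neighborhood. These requirements conflict, since the cutoffs themselves add dimensions. We resolve the conflict by splitting the error into levels. Cutting off a function of level $j-1$ produces a function of level $j$, and level $j$ is finite-dimensional only on neighborhoods half as large (Lemma \ref{lem:H}). The Lipschitz constant allowed at level $j$ is proportional to $2^{-j}$, so the sum over all levels is Lipschitz, while moving up one level costs only the fixed factor $\eta$.

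Sections \ref{ss:profiles}--\ref{ss:H} do not involve $X$. Sections \ref{ss:Z}--\ref{ss:flexible} construct $Z$ and establish its properties.

\subsection{Profiles} \label{ss:profiles}

\begin{definition}
A \textbf{profile} is a real sequence $t = (t_i)_{i \geq 1}$ with $\boldsymbol{\rho(t)} := \inf_i t_i > 0$. The set $\boldsymbol{\cP}$ of profiles is convex. We give it the possibly infinite distance $|t-t'| := \sup_i |t_i - t_i'|$. Lipschitz conditions on $\cP$ impose no restriction on pairs at infinite distance. Set $\boldsymbol{\mu_m(t)} := \min_{i \leq m} t_i$ for $m \geq 1$, and $\mu_0 := \infty$. For $j \geq 0$ and $m \geq 1$, define
$$\boldsymbol{U_{j,m}} := \{t \in \cP: \mu_m(t) \leq (1+2^{-j})\rho(t)\}.$$
\end{definition}

The functions $\rho$ and $\mu_m$, $m \geq 1$, are 1-Lipschitz. The sets $U_{j,m}$ decrease in $j$. For fixed $j$, they increase in $m$ and their union is $\cP$.

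\begin{lemma} \label{lem:product}
Let $\sigma: \cP \to \R$ be $\lambda$-Lipschitz with $\lambda \geq 1$, and set $\chi := \min\{1,\sigma_+/\rho\}$. Suppose that on $\{\chi > 0\}$, a function $h: \cP \to \R$ is $L$-Lipschitz and satisfies $|h| \leq B\rho$. Then $\chi h$ is $(L + (\lambda+1)B)$-Lipschitz on $\cP$, and $|\chi h| \leq B\rho$.
\end{lemma}

\begin{proof}
The function $\rho\chi = \min\{\rho,\sigma_+\}$ is $\lambda$-Lipschitz, so
$$\rho(t)|\chi(t)-\chi(t')| \leq |(\rho\chi)(t) - (\rho\chi)(t')| + |\rho(t)-\rho(t')| \leq (\lambda+1)|t-t'|.$$
To estimate $|(\chi h)(t) - (\chi h)(t')|$, we may assume $\chi(t) > 0$. The difference is at most
$$|\chi(t)-\chi(t')||h(t)| + \chi(t')|h(t)-h(t')|.$$
The first term is at most $(\lambda+1)B|t-t'|$. The second is zero if $\chi(t') = 0$, and at most $L|t-t'|$ otherwise. The bound on $|\chi h|$ is clear.
\end{proof}

\begin{lemma} \label{lem:disjoint}
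If $g,h: \cP \to \R$ are $L$-Lipschitz and $gh = 0$, then $g+h$ is $L$-Lipschitz.
\end{lemma}

\begin{proof}
Let $|t-t'| < \infty$. The estimate is clear if one of $g,h$ vanishes at both points. Otherwise we may assume $g(t) \neq 0$ and $h(t') \neq 0$, so that $h(t) = g(t') = 0$. The disjoint open sets $\{g \neq 0\}$ and $\{h \neq 0\}$ cannot cover the segment from $t$ to $t'$. Thus both functions vanish at some point $t''$ of the segment, and
$$|g(t) - h(t')| \leq L|t-t''| + L|t''-t'| = L|t-t'|. \qedhere$$
\end{proof}

\subsection{A Locally Finite McShane Formula}

\begin{definition}
For $t \in \cP$, let $\boldsymbol{n(t)}$ be the least $i$ with $t_i \leq 3\rho(t)$, and let $\boldsymbol{o(t)}$ be the least $i$ with $t_i \leq 4\rho(t)$. Set
$$\boldsymbol{p_i(t)} := t_i + 9\big(4\rho(t) - \mu_{i-1}(t)\big)_+,$$
and for a real sequence $a = (a_i)_{i \geq 1}$, set
$$\boldsymbol{D(a,t)} := \min_{i \leq n(t)} \big(a_i + p_i(t)\big).$$
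A \textbf{table} is an array $c = (c_{ik})_{1 \leq i < k}$ with $c_{ik} \in 2^{-k}\mathbb{Z} \cap [0,6k]$. For a table $c$, define
\begin{align*}
\boldsymbol{\Delta_c(t)} &:= \sup_{i<k} \big(\min\{c_{ik} - t_i - t_k, \ \mu_{k-1}(t) - 2\rho(t)\}\big)_+, \\
\boldsymbol{\psi_c(t)} &:= \big(1 - \Delta_c(t)/\rho(t)\big)_+.
\end{align*}
\end{definition}

Each $p_i$ is 46-Lipschitz, and $o(t) \leq n(t)$. If $t \in U_{0,m}$, then $n(t) \leq m$, and the terms with $k > m$ in the definition of $\Delta_c(t)$ vanish. In particular, $\Delta_c$ is finite everywhere, and it is 3-Lipschitz. Thus $\psi_c$ has the form in Lemma \ref{lem:product}, with $\sigma = \rho - \Delta_c$ and $\lambda = 4$.

\begin{lemma} \label{lem:McShane}
Let $c$ be a table, and suppose $|a_i - a_k| \leq c_{ik}$ for all $i < k$. Then on $\{\psi_c > 0\}$, the function $D(a,\cdot)$ is 49-Lipschitz and satisfies $|D(a,t) - a_{o(t)}| \leq 5\rho(t)$.
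\end{lemma}

\begin{proof}
Let $\psi_c(t) > 0$, that is, $\Delta_c(t) < \rho(t)$. If $i < k \leq n(t)$, then $\mu_{k-1}(t) - 2\rho(t) > \rho(t)$, and therefore
\begin{equation} \label{eq:triangle}
|a_i - a_k| \leq c_{ik} \leq t_i + t_k + \rho(t).
\end{equation}
Write $o := o(t)$. Since $\mu_{o-1}(t) > 4\rho(t)$, we have $p_o(t) = t_o \leq 4\rho(t)$, and so $D(a,t) \leq a_o + 4\rho(t)$. For every $i \leq n(t)$, \eqref{eq:triangle} gives
$$a_i + p_i(t) \geq a_i + t_i \geq a_o - t_o - \rho(t) \geq a_o - 5\rho(t).$$
This proves the second assertion.

Now suppose also $\psi_c(t') > 0$, put $s := |t-t'|$, and let $k \leq n(t')$ attain the minimum defining $D(a,t')$. If $k \leq n(t)$, then
$$D(a,t) \leq a_k + p_k(t) \leq D(a,t') + 46s.$$
If $k > n(t)$, then $\mu_{k-1}(t) \leq 3\rho(t)$, so $p_k(t) \geq t_k + 9\rho(t)$. Applying \eqref{eq:triangle} at $t'$ to the pair $o < k$ gives
$$a_o \leq a_k + t'_o + t'_k + \rho(t') \leq a_k + t_k + 5\rho(t) + 3s.$$
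Hence
$$D(a,t) \leq a_o + 4\rho(t) \leq a_k + p_k(t) + 3s \leq D(a,t') + 49s.$$
Exchanging $t$ and $t'$ finishes the proof.
\end{proof}

To make the dependence on $a$ locally of finite rank and still continuous, we round $a$ at random.

\begin{definition}
For a real sequence $a$ and $s \in [0,1)$, set $a^s_i := 2^{-i}\lfloor 2^i a_i + s \rfloor$, and define
$$\boldsymbol{\Dbar(a,t)} := \int_0^1 D(a^s,t)\,ds.$$
\end{definition}

We have $|a_i^s - a_i| \leq 2^{-i}$ and $\int_0^1 a_i^s\,ds = a_i$, and $a_i^s$ is nondecreasing in $a_i$. It follows that
$$|\Dbar(a,t) - \Dbar(a',t)| \leq \sum_{i \leq n(t)} |a_i - a_i'|.$$
Thus $\Dbar(a,t)$ is a continuous function of $a_1,\dots,a_{n(t)}$ alone.

\subsection{The Hierarchy of Error Terms} \label{ss:H}
For $j,b \geq 1$, define
$$\boldsymbol{\chi_{j,b}} := \min\{1,(\sigma_{j,b})_+/\rho\}, \qquad \sigma_{j,b} := 2^j\big((1+2^{1-j})\rho - \mu_b\big).$$
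Then $\chi_{j,b} = 1$ on $U_{j,b}$, and $\chi_{j,b} = 0$ outside $U_{j-1,b}$. The function $\sigma_{j,b}$ is $(2^{j+1}+2)$-Lipschitz, and $2^{j+1} + 3 \leq 2^{j+2}$. So by Lemma \ref{lem:product}, whenever $h$ is $L$-Lipschitz and $|h| \leq B\rho$,
\begin{equation} \label{eq:cutoff}
\chi_{j,b}h \text{ is } (L + 2^{j+2}B)\text{-Lipschitz} \quad \text{and} \quad |\chi_{j,b}h| \leq B\rho.
\end{equation}

\begin{definition} \label{def:H}
Let $\boldsymbol{\cA_0}$ be the set of functions $\psi_c D(a,\cdot)$ on $\cP$, where $c$ is a table and $a_i \in 2^{-i}\mathbb{Z} \cap [-3i,3i]$ for all $i$. For $j \geq 1$, let
$$\boldsymbol{\cA_j} := \{\chi_{j,b}h : b \geq 1, \ h \in \cA_{j-1}\}.$$
For $j \geq 0$, let $\boldsymbol{\cH_j}$ be the vector space of all $h: \cP \to \R$ such that, for every $m$, $h$ agrees on $U_{j,m}$ with a linear combination of members of $\cA_j$. No continuity is required of these functions.
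\end{definition}

\begin{lemma} \label{lem:H}
The following hold for all $j \geq 0$.
\begin{enumerate}
\item $\cH_j$ is closed in $\R^{\cP}$ for the topology of pointwise convergence.
\item For every $m$, there is a finite set $T_{j,m} \sbs U_{j,m}$ such that each $h \in \cH_j$ that vanishes on $T_{j,m}$ vanishes on $U_{j,m}$.
\item $\chi_{j+1,b}\cH_j \sbs \cH_{j+1}$ for every $b$.
\item If $c$ is a table and $|a_i| \leq 2i$ for all $i$, then $\psi_c\Dbar(a,\cdot) \in \cH_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that the members of $\cA_j$ have only finitely many distinct restrictions to $U_{j,m}$. For $j = 0$, the restriction is determined by $a_1,\dots,a_m$ and the entries $c_{ik}$ with $k \leq m$, each of which ranges over a finite set. For $j \geq 1$, the claim follows by induction, because $U_{j,m} \sbs U_{j-1,m}$ and $\chi_{j,b} = 1$ on $U_{j,m}$ for all $b \geq m$.

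These restrictions therefore span a finite-dimensional space of functions on $U_{j,m}$. Such a space is pointwise closed, and finitely many point evaluations separate its members. This gives (1) and (2). Item (3) follows from the definitions and the inclusion $U_{j+1,m} \sbs U_{j,m}$. For (4), note that $|a_i^s| \leq 3i$ and that $(a_1^s,\dots,a_m^s)$ takes finitely many values as $s$ varies. So on $U_{0,m}$, the function $\psi_c\Dbar(a,\cdot)$ is a convex combination of members of $\cA_0$.
\end{proof}

\begin{definition}
For $j \geq 1$, define
$$\boldsymbol{K_j} := \{g \in \cH_j : g \text{ is } 2^{-j}\Lambda\text{-Lipschitz and } |g| \leq 4^{-j}\Lambda\rho\},$$
with the topology of pointwise convergence.
\end{definition}

Each $K_j$ is convex and symmetric. It is compact by Lemma \ref{lem:H}(1) and Tychonoff's theorem. It is metrizable, because by Lemma \ref{lem:H}(2) the evaluations at the countable set $\bigcup_m T_{j,m}$ separate its points.

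\subsection{Construction of $Z$} \label{ss:Z}
Define the compact metrizable space
$$\boldsymbol{K} := B_{X^*} \times \prod_{j \geq 1} K_j,$$
and write its points as $\kappa = (\xi,(g_j)_{j \geq 1})$. We regard $X$ as a subspace of the separable space $C(K)$ through the linear isometry given by $x(\kappa) := \xi(x)$. For $t \in \cP$, define $\boldsymbol{e_{j,t}}, \boldsymbol{e_t} \in C(K)$ by
$$e_{j,t}(\kappa) := g_j(t), \qquad e_t := \sum_{j \geq 1} e_{j,t}.$$
The series converges in norm, and
\begin{equation} \label{eq:e}
\|e_t\| \leq \Lambda\rho(t)/3, \qquad \|e_t - e_{t'}\| \leq \Lambda|t-t'|.
\end{equation}

We recursively define closed subspaces $X = Z_0 \sbs Z_1 \sbs \dots$ of $C(K)$ and vectors $z_m \in Z_{m-1}$ with $\|z_m\| \leq m$. Fix a sequence of pairs $(k_m,l_m)_{m \geq 1}$ with $k_m < m$ in which every pair of integers $k \geq 0$, $l \geq 1$ occurs infinitely often. As soon as $Z_k$ has been defined, fix a dense sequence $(y_{k,l})_{l \geq 1}$ in it.

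At step $m$, let $\boldsymbol{z_m} := y_{k_m,l_m}$ if this vector has norm at most $m$, and $z_m := 0$ otherwise. For $i < m$, set
$$c_{im} := 2^{-m}\big\lceil 2^{m+1}\|z_i - z_m\| \big\rceil + 2^{-i} + 2^{-m}.$$
Call a profile $t$ $\boldsymbol{m}$\textbf{-admissible} if $t \in U_{0,m}$ and $c_{ik} \leq t_i + t_k$ for all $i < k \leq m$. For $t \in U_{0,m}$, define $\boldsymbol{v_t} \in C(K)$ by
$$v_t(\kappa) := \Dbar\big((z_i(\kappa))_i,t\big).$$
This uses only $z_1,\dots,z_{n(t)}$, which have already been chosen, and it does not depend on $m$. Let $\boldsymbol{Z_m}$ be the closed linear span of $Z_{m-1}$ and the vectors
$$\boldsymbol{u_t} := v_t + e_t, \qquad t \text{ $m$-admissible}.$$
This completes the recursion, and $v_t$ is now defined for every $t \in \cP$. Let $\boldsymbol{Z}$ be the closure of $\bigcup_m Z_m$. Every tail of the sequence $(z_i)$ is dense in $Z$.

From now on, $\boldsymbol{c}$ denotes the array just constructed, and $\boldsymbol{\psi} := \psi_c$. For $i < k$, we have
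\begin{equation} \label{eq:table}
2\|z_i - z_k\| + 2^{-i} + 2^{-k} \leq c_{ik} \leq 2\|z_i - z_k\| + 2^{-i} + 2^{1-k}.
\end{equation}
The right side is at most $6k$, so $c$ is indeed a table. If $t$ is $m$-admissible for some $m$, then $\Delta_c(t) = 0$ and $\psi(t) = 1$.

\begin{lemma} \label{lem:v}
Let $t,t' \in \{\psi > 0\}$. If $|a_i - a_k| \leq 2\|z_i - z_k\|$ for all $i,k$, then
$$|\Dbar(a,t) - \Dbar(a,t')| \leq 49|t-t'|, \qquad |\Dbar(a,t) - a_{o(t)}| \leq 5\rho(t).$$
Consequently, $\|v_t - v_{t'}\| \leq 49|t-t'|$ and $\|v_t - z_{o(t)}\| \leq 5\rho(t)$.
\end{lemma}

\begin{proof}
By \eqref{eq:table}, each rounded sequence $a^s$ satisfies the hypothesis of Lemma \ref{lem:McShane}. Integrate the conclusions over $s$, using $\int_0^1 a^s_{o(t)}\,ds = a_{o(t)}$. For the last sentence, take $a = (z_i(\kappa))_i$ for each $\kappa \in K$.
\end{proof}

\begin{lemma} \label{lem:operators}
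Every bounded operator $T: X \to C[0,1]$ extends to $Z$ with the same norm.
\end{lemma}

\begin{proof}
We may assume $\|T\| = 1$. For $s \in [0,1]$, define $\xi_s \in B_{X^*}$ by $\xi_s(x) := (Tx)(s)$. The map $s \mapsto (\xi_s,0) \in K$ is continuous. Hence $(\tilde{T}z)(s) := z(\xi_s,0)$ defines a contraction $Z \to C[0,1]$ extending $T$.
\end{proof}

\subsection{The Retraction}

\begin{theorem} \label{thm:retract}
$Z$ is an absolute $1500$-Lipschitz retract.
\end{theorem}

\begin{proof}
Let $(W,d)$ be a metric space containing $Z$. Since $Z$ is complete, it is closed in $W$. For $w \in W \setminus Z$, set
$$t^w_i := 2d(w,z_i) + 2^{1-i}.$$
Every tail of $(z_i)$ is dense in $Z$, so $\rho(t^w) = 2\,\dist(w,Z) > 0$ and $t^w \in \cP$. By \eqref{eq:table} and the triangle inequality, $c_{ik} \leq t^w_i + t^w_k$ for all $i < k$. Thus $t^w$ is $m$-admissible for large $m$. Define $R: W \to Z$ by $R(w) := u_{t^w}$ for $w \notin Z$, and $R(z) := z$ for $z \in Z$.

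If $w,w' \notin Z$, then $|t^w - t^{w'}| \leq 2d(w,w')$. Lemma \ref{lem:v} and \eqref{eq:e} give
$$\|R(w) - R(w')\| \leq 2(49+\Lambda)d(w,w') \leq 1500\,d(w,w').$$
Now let $w \notin Z$ and $z \in Z$, and write $t := t^w$ and $o := o(t)$. We have $d(w,z_o) \leq t_o/2 \leq 2\rho(t)$ and $\rho(t) \leq 2d(w,z)$. Therefore
\begin{align*}
\|R(w) - z\| &\leq \|v_t - z_o\| + \|e_t\| + d(z_o,w) + d(w,z) \\
&\leq (7 + \Lambda/3)\rho(t) + d(w,z) \leq 1500\,d(w,z). \qedhere
\end{align*}
\end{proof}

\subsection{A Flexible Set of Point Evaluations} \label{ss:flexible}

\begin{definition}
For $N \geq 1$, a point $\kappa = (\xi,(g_j)) \in K$ is $\boldsymbol{N}$\textbf{-supported} if
\begin{itemize}
\item $\xi = 0$,
\item $g_j = 0$ for $j > N$,
\item $g_j$ vanishes outside $U_{j-1,N}$ for $j \leq N$.
\end{itemize}
Evaluation at such a point annihilates $X$, so it defines an element of $B_{(Z/X)^*}$. Let $\boldsymbol{S}$ be the set of all these functionals, over all $N$.
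\end{definition}

\begin{theorem} \label{thm:flexible}
$S$ is $\eta$-flexible relative to $C(K)/X$.
\end{theorem}

\begin{proof}
The set $S$ is bounded, and it is nonempty because the zero point of $K$ is 1-supported. Let $\kappa = (0,(g_j))$ be $N$-supported. Let $E \sbs C(K)$ be the span of the finite set
$$\{z_1,\dots,z_N\} \cup \{v_t : t \in T_{0,N}\} \cup \{e_{j,t} : 1 \leq j \leq N, \ t \in T_{j,N}\}.$$
Let $\theta \in B_{C(K)^*}$ vanish on $X + E$. It suffices to find $b$-supported points $\kappa^b$, $b \geq N$, that converge in $K$ to a point $\kappa'$ satisfying
\begin{equation} \label{eq:goal}
z(\kappa') = z(\kappa) + \eta\theta(z) \qquad \text{for all } z \in Z.
\end{equation}
We will use the fact that $\theta$ is a weak* limit of absolutely convex combinations of point evaluations.

\medskip
\noindent\emph{Step 1: The linear corrections.} For $j \geq 1$, define
$$r_j(t) := \eta\theta(e_{j,t}).$$
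The function $t \mapsto \theta(e_{j,t})$ is a pointwise limit of absolutely convex combinations of members of $K_j$, so it belongs to $K_j$. Thus $r_j \in \eta K_j$. If $j \leq N$, then $r_j$ vanishes on $T_{j,N}$, and hence on $U_{j,N}$.

\medskip
\noindent\emph{Step 2: The nonlinear correction.} Set $a_i := z_i(\kappa)$ and $a_i' := a_i + \eta\theta(z_i)$. Both sequences are obtained by applying a functional of norm at most 2 to $(z_i)$, so Lemmas \ref{lem:H}(4) and \ref{lem:v} apply to both. Define
$$F(t) := \eta\theta(v_t) + \Dbar(a,t) - \Dbar(a',t), \qquad r_0 := \psi F.$$
By Lemma \ref{lem:H}(4), the function $t \mapsto \psi(t)v_t(\tilde\kappa)$ belongs to $\cH_0$ for each $\tilde\kappa \in K$. By Lemma \ref{lem:H}(1), so does $t \mapsto \psi(t)\theta(v_t)$. Hence $r_0 \in \cH_0$.

The function $t \mapsto \psi(t)\theta(v_t)$ vanishes on $T_{0,N}$, and hence on $U_{0,N}$. Also $\Dbar(a,t) = \Dbar(a',t)$ for $t \in U_{0,N}$, because $n(t) \leq N$ and $a_i = a_i'$ for $i \leq N$. Therefore $r_0$ vanishes on $U_{0,N}$.

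By Lemma \ref{lem:v}, $F$ is $147$-Lipschitz on $\{\psi > 0\}$. Writing $o := o(t)$ and using $a'_o = a_o + \eta\theta(z_o)$, we have
$$F(t) = \eta\theta(v_t - z_o) + \big(\Dbar(a,t) - a_o\big) - \big(\Dbar(a',t) - a'_o\big).$$
So the same lemma gives $|F| \leq 15\rho$ on $\{\psi > 0\}$. By Lemma \ref{lem:product} with $\lambda = 4$, the function $r_0$ is $222$-Lipschitz on $\cP$, and $|r_0| \leq 15\rho$.

\medskip
\noindent\emph{Step 3: Moving each correction up one level.} We claim that
\begin{equation} \label{eq:shift}
\chi_{j,b}r_{j-1} \in K_j \qquad \text{for all } j,b \geq 1.
\end{equation}
This function belongs to $\cH_j$ by Lemma \ref{lem:H}(3), and we estimate it by \eqref{eq:cutoff}. For $j = 1$, its Lipschitz constant is at most $222 + 8 \cdot 15 = 342 \leq \Lambda/2$, and its absolute value is at most $15\rho \leq \Lambda\rho/4$. For $j \geq 2$, its Lipschitz constant is at most
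$$\eta\Lambda\big(2^{1-j} + 2^{j+2}4^{1-j}\big) = 18\eta\Lambda2^{-j} = 2^{-j}\Lambda,$$
and its absolute value is at most $\eta4^{1-j}\Lambda\rho \leq 4^{-j}\Lambda\rho$. This proves \eqref{eq:shift}.

Next, $g_jr_{j-1} = 0$ for every $j \geq 1$. For $j > N$, this holds because $g_j = 0$. For $j \leq N$, the function $g_j$ vanishes outside $U_{j-1,N}$, while $r_{j-1}$ vanishes on $U_{j-1,N}$ by Steps 1 and 2. So \eqref{eq:shift} and Lemma \ref{lem:disjoint} show that $g_j + \chi_{j,b}r_{j-1} \in K_j$. For $b \geq N$, define $\kappa^b := (0,(g_j^b)) \in K$ by
$$g_j^b := \begin{cases} g_j + \chi_{j,b}r_{j-1} & j \leq b, \\ 0 & j > b. \end{cases}$$
The point $\kappa^b$ is $b$-supported, since $g_j$ and $\chi_{j,b}$ both vanish outside $U_{j-1,b}$. For fixed $j$ and $t$, we have $\chi_{j,b}(t) = 1$ for all large $b$. Hence $\kappa^b$ converges in $K$ to
$$\kappa' := \big(0,(g_j + r_{j-1})_{j \geq 1}\big).$$

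\medskip
\noindent\emph{Step 4: Verification of \eqref{eq:goal}.} The vectors $z$ satisfying the identity in \eqref{eq:goal} form a closed subspace. It contains $Z_0 = X$, on which all three terms vanish. Suppose it contains $Z_{m-1}$. Since $z_1,\dots,z_m \in Z_{m-1}$, we have $z_i(\kappa') = a_i'$ for $i \leq m$. Let $t$ be $m$-admissible. Then $n(t) \leq m$ and $\psi(t) = 1$, so $v_t(\kappa') = \Dbar(a',t)$ and $r_0(t) = F(t)$. Therefore
\begin{align*}
u_t(\kappa') &= \Dbar(a',t) + \sum_{j \geq 1} g_j(t) + F(t) + \sum_{j \geq 1} r_j(t) \\
&= \Dbar(a,t) + e_t(\kappa) + \eta\theta(v_t) + \eta\theta(e_t) \\
&= u_t(\kappa) + \eta\theta(u_t).
\end{align*}
Thus the subspace contains $Z_m$. By induction, it contains $Z$.
\end{proof}

\section{Open Questions}
We end with three questions that we were unable to settle. The construction uses an enumeration of a dense subset of $Z$ in an essential way, so it says nothing about the first.

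\begin{question}
Does Question \ref{q:ext} have a positive answer for nonseparable RNP spaces?
\end{question}

The spaces $c_0$ and $C[0,1]$ are absolute 2-Lipschitz retracts (\cite{L}, \cite{K07}).

\begin{question}
Can the constant $1500$ in Theorem \ref{thm:main} be replaced by $2+\eps$ for every $\eps > 0$?
\end{question}

The space in Corollary \ref{cor:uniform} is a Lipschitz retract of $C[0,1]$ and has $C[0,1]$ as a factor up to uniform homeomorphism.

\begin{question}
Is $C[0,1]$ uniformly homeomorphic to a space with the RNP and the Schur property? Is it biLipschitz homeomorphic to a space with the Schur property?
\end{question}

\begin{thebibliography}{99}

\bibitem{A} I.~Aharoni, \emph{Every separable metric space is Lipschitz equivalent to a subset of $c_0^+$}, Israel J. Math. \textbf{19} (1974), 284--291.

\bibitem{AGPP} R.~J. Aliaga, C.~Gartland, C.~Petitjean, and A.~Proch\'azka, \emph{Purely 1-unrectifiable metric spaces and locally flat Lipschitz functions}, Trans. Amer. Math. Soc. \textbf{375} (2022), 3529--3567.

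\bibitem{BL} Y.~Benyamini and J.~Lindenstrauss, \emph{Geometric Nonlinear Functional Analysis, Vol.~1}, Amer. Math. Soc. Colloq. Publ. 48, 2000.

\bibitem{BD} J.~Bourgain and F.~Delbaen, \emph{A class of special $\mathcal{L}_\infty$ spaces}, Acta Math. \textbf{145} (1980), 155--176.

\bibitem{BP} J.~Bourgain and G.~Pisier, \emph{A construction of $\mathcal{L}_\infty$-spaces and related Banach spaces}, Bol. Soc. Brasil. Mat. \textbf{14} (1983), 109--123.

\bibitem{CG} J.~M.~F. Castillo and M.~Gonz\'alez, \emph{Three-space Problems in Banach Space Theory}, Lecture Notes in Math. 1667, Springer, 1997.

\bibitem{CK} J.~Cheeger and B.~Kleiner, \emph{Differentiability of Lipschitz maps from metric measure spaces to Banach spaces with the Radon-Nikod\'ym property}, Geom. Funct. Anal. \textbf{19} (2009), 1017--1028.

\bibitem{DFJP} W.~J. Davis, T.~Figiel, W.~B. Johnson, and A.~Pe\l czy\'nski, \emph{Factoring weakly compact operators}, J. Funct. Anal. \textbf{17} (1974), 311--327.

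\bibitem{G} C.~Gartland, \emph{Lipschitz free spaces over locally compact metric spaces}, Studia Math. \textbf{258} (2021), 317--342.

\bibitem{HM} S.~Heinrich and P.~Mankiewicz, \emph{Applications of ultrapowers to the uniform and Lipschitz classification of Banach spaces}, Studia Math. \textbf{73} (1982), 225--251.

\bibitem{K04} N.~J. Kalton, \emph{Spaces of Lipschitz and H\"older functions and their applications}, Collect. Math. \textbf{55} (2004), 171--217.

\bibitem{K07} N.~J. Kalton, \emph{Extending Lipschitz maps into $C(K)$-spaces}, Israel J. Math. \textbf{162} (2007), 275--315.

\bibitem{L} J.~Lindenstrauss, \emph{On nonlinear projections in Banach spaces}, Michigan Math. J. \textbf{11} (1964), 263--287.

\bibitem{O} OpenAI, \emph{Bi-Lipschitz absorption of $c_0$ without a linear copy of $c_0$}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Pe} A.~Pe\l czy\'nski, \emph{Banach spaces on which every unconditionally converging operator is weakly compact}, Bull. Acad. Polon. Sci. \textbf{10} (1962), 641--648.

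\bibitem{S} J.~Su\'arez, \emph{Separable $\mathcal{L}_\infty$-spaces with Kalton's property $Q$}, preprint, 2026, arXiv:2611.12764.

\end{thebibliography}

\end{document}
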